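\documentclass[10pt,fleqn]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\dy}{\partial}
\newcommand{\gb}{\nabla}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\EV}{{\sf E}\,}
\newcommand{\PR}{{\sf P}}
\newcommand{\sx}{{\sf x}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Spectral gap for the projective process]
{Spectral gap for the projective process:\\stochastic Navier--Stokes case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a passive tracer, or an infinitesimal perturbation of the vorticity $\om$, carried by a two-dimensional Navier--Stokes flow with white-in-time forcing on every Fourier mode.
In 2024, Hairer, Punshon-Smith, Rosati and Yi conjectured that the projective process $(\om,w/\|w\|)$ has a spectral gap.
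Its stationary measure has since been shown to be unique.
We prove the conjecture, for every Reynolds number and every positive diffusivity.
It follows that finite-time Lyapunov exponents obey a central limit theorem with positive variance and a local large deviation principle.
We also prove that the top exponents of the Galerkin truncations converge to that of the full equations.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The rate at which a flow erases a pattern of dye, or amplifies a small error, is a Lyapunov exponent.
Experiments and computations only see growth rates over finite times, and one would like to know how far these lie from their limit.
For products of independent random matrices the answer is classical.
Building on the work of Furstenberg \cite{F63}, Le Page \cite{LP82} showed that the direction of the evolving vector is a Markov chain with a spectral gap, and deduced a central limit theorem and large deviation estimates.
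Bougerol \cite{B88} extended this to Markovian products.

For a parabolic equation the space of directions is not compact.
The solution may escape to ever higher wavenumbers and decay faster than any exponential, as it does in the examples of Rowan \cite{R25}.
Hairer and Rosati \cite{HR23} excluded this, and proved a spectral gap, for linear equations with a multiplicative noise that is white in time.
When the coefficient is a stochastic Navier--Stokes flow, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved that the top exponent is finite and constructed a stationary measure for the direction $\pi$.
They conjectured that a spectral gap holds for every positive diffusivity.

More recently, uniqueness of the stationary measure was proved by Lian, Liu and Lu \cite{LLL} for the linearised equations, and by Punshon-Smith and Rosati \cite{PR} for these and for the tracer.
The latter paper lists the spectral gap, the central limit theorem and large deviations as open, and notes that no exponential moment of $\|\gb\pi\|^2$ is available.
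Here we obtain an exponential moment for its time integral (Prop.~\ref{t:exp}), prove the conjecture (Thm.~\ref{t:gap}), and derive the limit theorems (Thm.~\ref{t:clt}).
Convergence of the Galerkin exponents is Thm.~\ref{t:gal}.

Our starting point is the proof by Jolly and Wirosoetisno \cite{JW} of the Batchelor--Howells--Townsend (BHT) tracer spectrum \cite{BHT} for large velocities.
They cut Fourier space at a wavenumber set by the size of the velocity.
Below the cut they use nothing but bounds.
Above it diffusion dominates, and the leading term is the gradient of the large-scale tracer times a high mode of the velocity.
As that mode is independent of the large scales, the term cannot be cancelled.
We apply this idea to the adjoint equation, where it shows that the high modes of $w$ must feed the low ones.
That noise drives such a transfer is the ``high-frequency stochastic instability'' of \cite{HR23,HPRY}; what we add is a small-ball estimate for it that is strong enough to give exponential moments.

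Our method has limits.
Every mode must be forced, and we do not track how the gap depends on the diffusivity or the Reynolds number.
The large deviation principle holds only near the exponent.
Nothing is claimed about the sign of the exponent.

\bigskip\hbox to\hsize{\qquad\hrulefill\qquad}\medskip

We work on the torus $[0,2\pi]^2$ with real functions of zero mean, and write $e_k=\ex^{\mathrm{i}k\cdot x}$ for $k\in\mathbb{Z}^2\backslash\{0\}$.
The velocity with vorticity $g$ is $u_g:=\gb^\perp\Delta^{-1}g$.
The flow is governed by
\begin{equation}\label{q:sns}
  \dd\om + u_\om\cdot\gb\om\,\dd t = (\Delta\om+f)\,\dd t + \dd W,
  \qquad W=\textstyle\sum_k\sigma_kW_k\,e_k .
\end{equation}
Here $f$ is a smooth steady force, possibly zero, and the $W_k$ are standard complex Brownian motions, independent except that $W_{-k}=\overline{W_k}$.
We assume that $\sigma_{-k}=\sigma_k$ and, for some $a>0$,
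\begin{equation}\label{q:noise}
  \textstyle\sum_k|k|^3\sigma_k^2<\infty
  \quad\text{and}\quad
  \inf_k|k|^a\sigma_k>0 .
\end{equation}
This covers the noises of \cite{HPRY,PR}.
The viscosity has been scaled to one, and $f$ and $W$ may be arbitrarily large.
Solutions exist pathwise in $C_tH^{3/2}\cap L^2_tH^{5/2}$ (cf.~\cite{KS12}).

Given $\kappa>0$ and $\rho\in\{0,1\}$, the linear equation is
\begin{equation}\label{q:w}
  \dy_tw = \kappa\Delta w - B(\om,w),
  \qquad B(g,w)=B_\rho(g,w):=u_g\cdot\gb w+\rho\,u_w\cdot\gb g .
\end{equation}
The tracer is the case $\rho=0$, and the linearisation of \eqref{q:sns} is the case $\rho=\kappa=1$.
With $j\wedge k:=j_1k_2-j_2k_1$,
\begin{equation}\label{q:b}
  B(e_j,e_k)=b(j,k)\,e_{j+k},\qquad b(j,k)=(j\wedge k)\bigl(|j|^{-2}-\rho|k|^{-2}\bigr).
\end{equation}

\noindent{\bf Notation:}
We put $\|w\|_s^2=\sum|k|^{2s}|\hat w_k|^2$ and $\|w\|=\|w\|_0$, with inner products $(\cdot,\cdot)_s$ and $(\cdot,\cdot)$ extended bilinearly to complex functions.
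We write $H$ for $L^2$, and $w^{<\Lambda}$ for the part of $w$ with $|k|<\Lambda$.
The constants $c,C>0$ may depend on $f$, $\sigma$ and $\kappa$, but not on initial data.

The solution operator of \eqref{q:w}, with a path $\eta$ in place of $\om$, is $A^\eta_{s,t}$.
We abbreviate $A_{s,t}=A^\om_{s,t}$ and $A_t=A_{0,t}$.
The direction of $w_t$ is $\pi_t=\pm w_t/\|w_t\|$, and its mean wavenumber is $R(\pi_t):=\|\pi_t\|_1\ge1$.
The distance between directions is $d(\pi,\pi'):=\|\pi\wedge\pi'\|$, the sine of their angle.
The \emph{projective process} is $\sx_t=(\om_t,\pi_t)$, on the space $\mathcal{X}$ of pairs with $\om\in H^{3/2}$ and $\pi\in H^1$.
Its Markov semigroup is $P_t$.

The following inequalities are proved in Appendix~\ref{s:ab}.

\begin{lemma}\label{t:basic}
We have
\begin{align}
  &\|B(g,w)\|_{-3/2}\le C\|g\|\,\|w\|, \label{q:b1}\\
  &\|B(g,w)\|_{s-1}\le C\|g\|_{3/2}\|w\|_s\qquad\text{for }s=0,1, \label{q:b2}\\
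  &|(B(g,w),\psi)|\le C\|g\|_{-1}\|w\|_{-\rho}\|\psi\|_{7/2}, \label{q:b3}\\
  &|(u_g\cdot\gb g,g)_{3/2}|\le C\|g\|_{9/8}\|g\|_{3/2}^2, \label{q:b4}\\
  &|(u_g\cdot\gb\psi,\psi)_{7/2}|\le C\|g\|_{5/2}\|\psi\|_{7/2}^2 . \label{q:b5}
\end{align}
The first two hold for each term of $B$ separately.
\end{lemma}

By \eqref{q:b1}, the Duhamel iteration for \eqref{q:w} has kernel at most $C(t-s)^{-3/4}\|\eta(s)\|$.
For $\eta\in\mathcal{E}_T:=L^8(0,T;H)$, this kernel has arbitrarily small norm on $L^\infty(0,T)$ with a weight $\ex^{-\lambda t}$, $\lambda$ large.
Hence $\eta\mapsto A^\eta_{0,T}$ is an entire function on the complexification of $\mathcal{E}_T$, whose Taylor series at $0$ is the Duhamel series.

We shall also need three facts about the coefficients \eqref{q:b}, proved in Appendix~\ref{s:alg}.

\begin{lemma}\label{t:alg}
{\rm(i)} There are $c_1$ and $N_0$ with the following property.
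For every unit $w\in H^1$ there are a real $g$ with $\|g\|_{-1}=1$ and modes $|j|\le4R(w)$, and $\psi_0\in\{\pm\cos l\cdot x,\pm\sin l\cdot x\}$ with $|l|^2\le2$, such that
\[
  (B(g,w),\psi_0)\ge c_1\|w\|_{-\rho}.
\]
If $w$ has only modes $|k|\le N$ and $N\ge N_0$, the same is true of $g$.

{\rm(ii)} For non-zero $v,\psi\in H$, the function $\eta\mapsto(A^\eta_{0,1}v,\psi)$ is not constant.

{\rm(iii)} There are a smooth steady $\eta_*$, a real $\lambda_*$ and non-zero $v_*,\psi_*\in H$ such that $\ex^{-\lambda_*T}A^{\eta_*}_{0,T}\to(\,\cdot\,,\psi_*)\,v_*$ in operator norm as $T\to\infty$.
\end{lemma}

\section{The full equations: all modes forced}\label{s:full}

We measure the flow by
\begin{equation}\begin{aligned}
  &\Phi(\om):=\|\om\|^2+(1+\|\om\|_{3/2}^2)^{1/3},\qquad X(t):=\|\om_t\|_{5/2},\\
  &D:=\sup_{t\le3}\Phi(\om_t)+\int_0^3X^{14/13}\,\dd t .
\end{aligned}\end{equation}
What matters about the power $14/13$ is that it exceeds one.
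The global bounds that we need are the following.

\begin{lemma}\label{t:glob}
There is $\theta_0<1$ such that, for all small $\epsilon>0$ and all $t\in[1,2]$,
\begin{equation}\label{q:D}
  \EV\ex^{\epsilon D}\le C\ex^{C\epsilon\Phi(\om_0)}
  \quad\text{and}\quad
  \EV\ex^{\epsilon\Phi(\om_t)}\le C\ex^{\epsilon\theta_0\Phi(\om_0)}.
\end{equation}
A solution of \eqref{q:w} with $0\ne w_0\in H^1$ never vanishes, and $R=R(\pi_t)$ satisfies
\begin{equation}\label{q:R}
  \frac{\dd}{\dd t}\log\|w\|\le-\kappa R^2+CX
  \quad\text{and}\quad
  \frac{\dd}{\dd t}R^2\le C\|\om\|_{3/2}^2R^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $Y=\|\om\|_{3/2}^2$ and $r=\|\om\|_1$.
Interpolation gives $\|\om\|_{9/8}\le r^{11/12}X^{1/12}$ and $Y\le r^{4/3}X^{2/3}$.
The right side of \eqref{q:b4} is therefore at most $X^2/2$ unless $X\le Cr^{9/5}$, and in that case $\|\om\|_{9/8}Y^{1/3}\le Cr^{86/45}$.
As in \cite{FGT}, we differentiate a concave power of $Y$. It\^o's formula gives
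\[
  \dd(1+Y)^{1/3}+cX^2(1+Y)^{-2/3}\dd t\le C(1+r^{86/45})\,\dd t+\dd M_1,
  \qquad \dd\langle M_1\rangle\le C\,\dd t .
\]
For $Y\ge1$ we have $X^2(1+Y)^{-2/3}\ge cX^{14/9}r^{-8/9}$, while $X^{14/13}=(X^{14/9}r^{-8/9})^{9/13}(r^2)^{4/13}$.
So in all cases $X^{14/13}\le C(1+r^2+X^2(1+Y)^{-2/3})$.
We add the enstrophy balance, whose dissipation $2r^2$ absorbs $r^{86/45}$, and use $X^2\ge Y$ to get
\[
  \dd\Phi+c\,(\Phi+X^{14/13})\,\dd t\le C\,\dd t+\dd M,\qquad \dd\langle M\rangle\le C\Phi\,\dd t .
\]
The exponential martingale inequality, applied to this and to the corresponding inequality for $\ex^{ct/2}\Phi$, gives \eqref{q:D}.

The first part of \eqref{q:R} is the energy inequality, since $\|\gb\om\|_{L^\infty}\le CX$.
The second is the computation of Bardos and Tartar \cite{BT73}. With $q=(-\Delta-R^2)\pi$,
\[
  \frac{\dd}{\dd t}R^2=-2\kappa\|q\|^2-2(q,B(\om,\pi))\le\frac{1}{2\kappa}\|B(\om,\pi)\|^2,
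\]
and we apply \eqref{q:b2}.
Thus $R$ stays locally bounded, so $w$ cannot reach zero.
\end{proof}

The next lemma moves the flow by a prescribed amount and then returns it \emph{exactly} to its old trajectory.
Only the low modes are controlled, those above the cut being slaved by diffusion.
This is the Foias--Prodi argument used in the ergodic theory of \eqref{q:sns} \cite{EMS,KS12}, with a cut that recedes to infinity as in \cite{LR95}.
We write $|h|_W^2:=\sum|\hat h_k|^2/\sigma_k^2$.

\begin{lemma}\label{t:steer}
Let $S\ge1$, $\Lambda_0\ge CS$, $\tau>0$ and $\tau'=\tau+1/\Lambda_0$.
Let $y=y^{<\Lambda_0}$ be $C^1$ on $[0,\tau]$, with $y(0)=0$, $y=0$ for $t\ge\tau$, and $\|y\|_{3/2}\le S$.
Let $d_0\in H^{3/2}$.
Then there is an adapted $h$, vanishing after $\tau'$, with
\begin{equation}\label{q:cost}
  |h|_W\le C\Lambda_0^{a+2}\bigl(\|d_0\|+\sup\|y\|+\sup\|\dy_ty\|\bigr),
\end{equation}
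such that the solution $\tilde\om$ with initial value $\om_0+d_0$ and noise $\tilde W=W+\int h\,\dd t$ satisfies
\begin{equation}\label{q:steer}
  \|\tilde\om-\om-y\|\le\|d_0\|+CS\Lambda_0^{-1}\sup\|y\|
  \quad\text{and}\quad
  \tilde\om_t=\om_t\ \text{ for }t\ge\tau'
\end{equation}
on the event $\{\sup_{t\le\tau'}\|\om_t\|_{3/2}<S\}$.
\end{lemma}

\begin{proof}
Let $\Lambda(t)=\Lambda_0$ for $t\le\tau$ and $\Lambda(t)=1/(\tau'-t)$ for $\tau<t<\tau'$.
Write $\tilde\om=\om+y+e$ and take $h=\dy_ty-\Delta y-\Lambda^2e^{<\Lambda}$, switching $h$ off at $\tau'$ or when $\|\om\|_{3/2}$ first reaches $S$.
Until then,
\[
  \dy_te-\Delta e+\Lambda^2e^{<\Lambda}=-B_1(\om,y+e)-B_0(y+e,y+e).
\]
We pair this with $e$.
Since $(B_0(y+e,e),e)=0$, \eqref{q:b2} bounds the right side by $CS(\|y\|+\|e\|)\|e\|_1$.
Using $\frac12\|e\|_1^2+\Lambda^2\|e^{<\Lambda}\|^2\ge\frac12\Lambda^2\|e\|^2$ and $\Lambda\ge CS$, we find
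\[
  \frac{\dd}{\dd t}\|e\|^2+\tfrac12\Lambda^2\|e\|^2\le CS^2\|y\|^2 .
\]
This gives the first claim in \eqref{q:steer}.
For $t>\tau$ it gives $\|e(t)\|\le\|e(\tau)\|\ex^{-(\Lambda(t)-\Lambda_0)/4}$, so $e(\tau')=0$.
Finally, \eqref{q:cost} follows from \eqref{q:noise} and $\Lambda^{a+2}\ex^{-(\Lambda-\Lambda_0)/4}\le C\Lambda_0^{a+2}$.
\end{proof}

If $\int|h|_W^2\,\dd t\le\varkappa^2$ surely, Girsanov's theorem gives, for every measurable set $E$ of noise paths,
\begin{equation}\label{q:gir}
  |\PR(\tilde W\in E)-\PR(W\in E)|\le C\varkappa,
  \qquad
  \PR(\tilde W\in E)\le\ex^{C\varkappa^2}\PR(W\in E)^{1/2}.
\end{equation}
Take $y=0$ and $\tau=1$, with $S$ so large that the event in the lemma has probability at least $1/2$.
The second inequality then shows that the laws at time $2$ of two solutions started in a sublevel set of $\Phi$ have total variation distance at most $1-c$.
By \eqref{q:D} and Harris' theorem \cite{HM11}, \eqref{q:sns} has a unique stationary measure $\mu$, and
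\begin{equation}\label{q:harris}
  |\EV G(\om_t)-\mu(G)|\le C\ex^{-ct}\Phi(\om_0)\qquad\text{for measurable }|G|\le\Phi .
\end{equation}
With $\om_0$ distributed as $\mu$, the top exponent is the almost sure limit
\[
  \lambda_1:=\lim_{t\to\infty}t^{-1}\log\|A_t\| .
\]

\subsection{Short times}

We begin with an interval so short that a large-scale test function is hardly deformed by the flow.
Time is measured by the clock $N(t):=\int_0^t(1+X)\,\dd s$.
For a constant $c_0\le1$ fixed in the proof, define $t_1$ by $N(t_1)=c_0$, and let
\[
  L:=\sup_{t\le t_1}\log\bigl(\|w_0\|/\|w_t\|\bigr).
\]
Diffusion alone could make $L$ of order $R(\pi_0)^2$.
With noise, it is only of order $\log R(\pi_0)$.

\begin{prop}\label{t:short}
There is $\delta_0>0$ such that, for every $\sx_0\in\mathcal{X}$,
\begin{equation}\label{q:short}
  \EV\ex^{\delta_0L}\le C\bigl(\Phi(\om_0)+R(\pi_0)\bigr)^{1/2}.
\end{equation}
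\end{prop}

\begin{proof}
Let $\|w_0\|=1$ and let $Z\ge\Phi(\om_0)+R(\pi_0)$ be a large integer.
Put $\tau=Z^{-32}$ and $G=\{D<Z^2\}$.
By \eqref{q:D}, $\PR(G^c)\le C/Z$.
On $G$ we have $\|\om\|\le Z$ and $\|\om\|_{3/2}<Z^3$ on $[0,3]$, and $N(2\tau)\le c_0$ by H\"older's inequality.

Define $t_*\ge t_1$ by $N(t_*)-N(2\tau)=c_0$.
It depends only on the path after time $2\tau$.
By \eqref{q:R}, $L\le C-\log\|w_{t_*}\|$ on $G$.
We shall prove that
\begin{equation}\label{q:ball}
  \PR\bigl(\|w_{t_*}\|\le Z^{-\beta-34}\bigr)\le C/Z,\qquad\beta:=32a+100 .
\end{equation}
Integrating this tail gives \eqref{q:short} with $\delta_0=1/(2\beta+70)$.

We first bound the large-scale field.
Take $g$ and $\psi_0$ from Lemma~\ref{t:alg}(i) for $w_0$, so that $\|g\|\le4Z$.
The function $\psi(t):=A_{t,t_*}^*\psi_0$ solves
\[
  -\dy_t\psi=\kappa\Delta\psi+u_\om\cdot\gb\psi+\rho\,\Delta^{-1}\gb\cdot(\om\gb^\perp\psi).
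\]
By \eqref{q:b5}, and because $H^{5/2}$ is an algebra,
\[
  -\frac{\dd}{\dd t}\|\psi-\psi_0\|_{7/2}\le C(1+X)\bigl(1+\|\psi-\psi_0\|_{7/2}\bigr).
\]
Hence $\|\psi-\psi_0\|_{7/2}\le Cc_0$ on $[0,t_*]$, on the event $G$.
Using \eqref{q:b3} and $\|w_0\|_{-\rho}\ge1/Z$, we can fix $c_0$ so small that
\begin{equation}\label{q:bht}
  (B(g,w_0),\psi(t))\ge c_1/(2Z)\qquad\text{for }t\le t_* .
\end{equation}
Read as an action on $\psi$, this is the BHT term: a velocity mode at the wavenumber of $w_0$, multiplied by a large-scale gradient.

Next we isolate this term.
For $0<\xi\le Z^{1-\beta}$, apply Lemma~\ref{t:steer} with $d_0=0$, $S=Z^3$, $\Lambda_0=1/\tau$ and $y=\xi\sin^2(\pi t/\tau)\,g$ on $[0,\tau]$.
Then \eqref{q:cost} gives $\varkappa\le CZ^{-2}$.
Let $\tilde w$ solve \eqref{q:w} along $\tilde\om$, starting from $w_0$.
On $G$, the path $\tilde\om$ agrees with $\om$ after $2\tau$, so it has the same $t_*$.
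On $[0,2\tau]$, \eqref{q:steer} and Duhamel's formula with \eqref{q:b1} give
\[
  \|\tilde\om-\om-y\|\le C\xi Z^{-28},\qquad
  \|\tilde w-w_0\|\le C(\tau^{1/2}+\tau^{1/4})Z\le CZ^{-7}.
\]
By duality and \eqref{q:b3},
\begin{equation}\label{q:lin}
  (\tilde w_{t_*}-w_{t_*},\psi_0)=-\int_0^{2\tau}\!(B(\tilde\om-\om,\tilde w),\psi)\,\dd t
  =-\xi\,I+O(\xi\tau Z^{-6}).
\end{equation}
Here $I=\int_0^\tau\sin^2(\pi t/\tau)(B(g,w_0),\psi)\,\dd t$ does not depend on $\xi$, and $I\ge c_1\tau/(4Z)$ by \eqref{q:bht}.

Finally, take $\xi=iZ^{-\beta}$ for $i=1,\dots,Z$.
By \eqref{q:lin}, on $G$ the $Z$ numbers $(\tilde w_{t_*},\psi_0)$ are separated by at least $cZ^{-\beta-33}$.
So at most one of the $Z$ shifted noises belongs to the event in \eqref{q:ball}.
By \eqref{q:gir}, the probability $p$ of that event satisfies $Z(p-CZ^{-2})\le1+Z\,\PR(G^c)$, which is \eqref{q:ball}.
\end{proof}

\subsection{Long times}

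With a large constant $K$ to be fixed in Prop.~\ref{t:exp}, we put
\[
  V(\sx):=K\bigl(\Phi(\om)+\log R(\pi)\bigr).
\]
For $\alpha>0$, let $\mathcal{B}_\alpha$ be the Banach space of measurable functions on $\mathcal{X}$ for which
\[
  |\!|\!|\phi|\!|\!|:=\sup_\sx\ex^{-\alpha V(\sx)}|\phi(\sx)|+[\phi]<\infty,
  \qquad
  [\phi]:=\sup_{\om,\pi\ne\pi'}\frac{|\phi(\om,\pi)-\phi(\om,\pi')|}{d(\pi,\pi')^\alpha\,\ex^{\alpha V(\om,\pi)+\alpha V(\om,\pi')}} .
\]
It contains all bounded Lipschitz functions, and requires no continuity in $\om$.
Our main results are the following.

\begin{theorem}\label{t:gap}
Assume \eqref{q:noise}, and let $\kappa>0$ and $\rho\in\{0,1\}$.
The projective process has a unique stationary measure $\nu$, and for every sufficiently small $\alpha>0$ there are $c,C>0$ such that
\begin{equation}
  |\!|\!|P_t\phi-\nu(\phi)|\!|\!|\le C\ex^{-ct}\,|\!|\!|\phi|\!|\!|
  \qquad\text{for all }\phi\in\mathcal{B}_\alpha\text{ and }t\ge1 .
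\end{equation}
\end{theorem}

\begin{theorem}\label{t:clt}
In the same setting, let $S_t:=\log\|A_t\pi_0\|$.
There is a function $\Xi$, analytic in a disc $|z|<z_0$, with $\Xi(0)=0$, $\Xi'(0)=\lambda_1$ and $\varsigma^2:=\Xi''(0)>0$, such that the following hold for every $\sx_0\in\mathcal{X}$.
For $t\ge1$, with $\mathcal{N}$ the standard normal distribution function,
\begin{align}
  &|\EV S_t-\lambda_1t|\le C\ex^{\alpha V(\sx_0)}, \label{q:bias}\\
  &\sup_s\,\bigl|\PR\bigl(S_t-\lambda_1t\le s\,\varsigma\sqrt t\,\bigr)-\mathcal{N}(s)\bigr|\le C\ex^{\alpha V(\sx_0)}t^{-1/2}. \label{q:be}
\end{align}
For real $|z|<z_0$ we have $t^{-1}\log\EV\ex^{zS_t}\to\Xi(z)$, and for all small $\eps>0$,
\begin{equation}\label{q:ldp}
  \lim_{t\to\infty}\frac1t\log\PR\bigl(\pm(S_t/t-\lambda_1)\ge\eps\bigr)
  =-\sup_{-z_0<z<z_0}\bigl(z(\lambda_1\pm\eps)-\Xi(z)\bigr)<0 .
\end{equation}
\end{theorem}

\noindent
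A finite-time exponent $S_t/t$ thus has bias $O(1/t)$ and Gaussian scatter of exact order $t^{-1/2}$.
We return to numerical approximation after Thm.~\ref{t:gal}.

\section{Proof of Thms~\ref{t:gap} and~\ref{t:clt}}\label{s:pf}

The proof has four parts.
We first chain Prop.~\ref{t:short} to obtain exponential moments.
We then show that $\lambda_1$ is simple, again by means of Lemma~\ref{t:steer}.
The last two parts follow Le Page's scheme \cite{LP82}: the directions contract on average, and the moments of $\|w\|$ are found by perturbing $P_t$.

\subsection{Bounding $w$ from below}

Let
\[
  \Gamma_t:=\sup_{s\le t}\bigl(|S_s|+\log^+\|A_s\|\bigr)+\int_0^tR(\pi_s)^2\,\dd s .
\]

\begin{prop}\label{t:exp}
There are $K$, $\delta>0$ and $\theta<1$ such that, for $t\in[1,2]$ and $\sx_0\in\mathcal{X}$,
\begin{equation}\label{q:exp}
  \EV\exp\delta\bigl(\Gamma_t+V(\sx_t)\bigr)\le C\exp\bigl(\delta\theta V(\sx_0)\bigr).
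\end{equation}
\end{prop}

\begin{proof}
Define stopping times by $N(t_i)=ic_0$, and let $n$ be the number of $i\ge0$ with $t_i<2$.
By H\"older's inequality, $n\le CD^{13/14}$ and $t_{i+1}-t_i\ge\vartheta:=cD^{-13}$ for $i<n$.
Let $L_i$ be the quantity $L$ for the interval $[t_i,t_{i+1}]$, and let $R_i=R(\pi_{t_i})$.
By \eqref{q:short}, the strong Markov property and Fatou's lemma,
\[
  \EV\mathcal{M}\le1,\qquad
  \mathcal{M}:=\prod_{i<n}\frac{\ex^{\delta_0L_i}}{C(\Phi(\om_{t_i})+R_i)^{1/2}} .
\]
Since $\|\om\|_{3/2}^2\le D^3$, the second part of \eqref{q:R} gives
\begin{equation}\label{q:Rt}
  R(\pi_t)^2\le C\vartheta^{-1}\int_{t-\vartheta}^tR(\pi_s)^2\,\dd s\qquad\text{for }\vartheta\le t\le2 .
\end{equation}
Together with the first part, this yields $R_i^2\le CD^{13}(1+L_{i-1})$ for $1\le i<n$.
Therefore $\log(\Phi(\om_{t_i})+R_i)\le\delta_0L_{i-1}+C\log(2D)$, and the definition of $\mathcal{M}$ gives
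\[
  \tfrac12\delta_0\textstyle\sum_{i<n}L_i\le\log\mathcal{M}+\frac12\log R_0+Cn\log(2D)
  \le\log\mathcal{M}+\frac12\log R_0+CD .
\]
It is in the last step that we need $14/13>1$.

By \eqref{q:R}, $\Gamma_t\le C(\sum L_i+D)$.
By \eqref{q:Rt}, $R(\pi_t)^2\le CD^{13}\Gamma_t$, so $K\log R(\pi_t)\le\Gamma_t+D+C_K$.
Hence, with $C_1$ independent of $K$,
\[
  \Gamma_t+V(\sx_t)\le C_1\bigl(\log^+\mathcal{M}+\log R_0+D\bigr)+K\Phi(\om_t)+C_K .
\]
For $\delta$ small, depending on $K$, H\"older's inequality and \eqref{q:D} bound the left side of \eqref{q:exp} by
\[
  C\exp\delta\bigl(C_1\log R_0+(C_2+\theta_0K)\Phi(\om_0)\bigr),
\]
where $C_2$ is also independent of $K$.
We take $\theta=(1+\theta_0)/2$ and $K$ large.
\end{proof}

By Jensen's inequality, \eqref{q:exp} also holds for smaller $\delta$.
Iterating it gives $\lambda_1>-\infty$ and
\begin{equation}\label{q:V}
  \EV\ex^{\delta V(\sx_t)}\le C\exp\bigl(\delta\theta^{\lfloor t\rfloor}V(\sx_0)\bigr)\qquad\text{for }t\ge1 .
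\end{equation}
The sublevel sets of $V$ are compact in the topology of $H\times H$.
On them, $(\om,A)$ depends continuously on the initial data in that topology, by \eqref{q:b1} and \eqref{q:b2}.
So stationary measures exist by the Krylov--Bogolyubov argument, and each of them integrates $\ex^{\delta V}$.

\subsection{Separating $\lambda_1$ from $\lambda_2$}

The next lemma says that no analytic relation can tie the past of the flow to its future.
It is a version, with fixed endpoints, of the fact that a Malliavin derivative vanishes on the level sets of its function \cite{BH91}.
Analyticity in the noise is also used in \cite{PR}.

\begin{lemma}\label{t:zero}
Let $\Psi$ be a random entire function on $\mathcal{E}_T$.
Suppose it depends measurably on data known at time $0$ and on the path $(\om_t)_{t\ge T}$, and on nothing else.
Then $\Psi\equiv0$ almost surely on the event $\mathcal{Z}:=\{\Psi(\om|_{[0,T]})=0\}$.
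\end{lemma}

\begin{proof}
Let $y$ be a trigonometric polynomial with coefficients in $C_c^\infty(0,T)$.
Fix $S$ and a large $\Lambda_0$, and let $\mathcal{T}_\xi$ be the shift of the noise that Lemma~\ref{t:steer} gives for $\xi y$ and $d_0=0$.
As $\xi\to0$, the shift tends uniformly to the identity, and by \eqref{q:gir} it changes probabilities by $O(\xi)$.
Approximating $1_\mathcal{Z}$ in $L^1$ by bounded functions continuous in $W$, we see that $1_\mathcal{Z}\circ\mathcal{T}_\xi\to1_\mathcal{Z}$ in $L^1$.
The convergence is almost sure along a sequence.

On $G=\{\sup_{t\le T}\|\om_t\|_{3/2}<S\}$, the shift does not change the function $\Psi$.
So, almost surely on $\mathcal{Z}\cap G$ and far enough along the sequence,
\[
  0=\Psi(\tilde\om)=\Psi'(\om)(\tilde\om-\om)+O(\xi^2).
\]
By \eqref{q:steer}, $|\Psi'(\om)y|\le C_{y,T}\,S\Lambda_0^{-1}\|\Psi'(\om)\|$.
Letting $\Lambda_0\to\infty$ and then $S\to\infty$, we obtain $\Psi'(\om)y=0$ almost surely on $\mathcal{Z}$.

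The function $\eta\mapsto\Psi'(\eta)y$ satisfies the same hypotheses, so the argument can be repeated.
A countable set of such $y$ is dense in $\mathcal{E}_T$.
Hence all derivatives of $\Psi$ at $\om$ vanish.
\end{proof}

Combining this with Lemma~\ref{t:alg}(ii), we find that
\begin{equation}\label{q:irr}
  (A_1v,\psi)\ne0\quad\text{almost surely}
\end{equation}
whenever $v\ne0$ is known at time $0$ and $\psi\ne0$ is a function of $(\om_t)_{t\ge1}$.

Now let $(\om_t)_{t\in\mathbb{R}}$ be stationary.
Write $\cF^-_t$ and $\cF^+_t$ for the $\sigma$-algebras of the path before and after time $t$.
We use two known results.

The first is the multiplicative ergodic theorem for compact operators \cite{R82,GTQ}.
Since $\lambda_1>-\infty$, there is an invariant splitting $H=E_t\oplus F_t$ with $m:=\dim E_t<\infty$.
Here $E_t$ is $\cF_t^-$-measurable and $F_t$ is $\cF_t^+$-measurable.
Vectors outside $F_t$ grow at rate $\lambda_1$, and those in $F_t$ at a smaller rate.
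The norm $\|{\wedge^2}A_t\|$ grows at a rate $\lambda_1+\lambda_2\ge-\infty$, with $\lambda_2<\lambda_1$ exactly when $m=1$.

The second is Ledrappier's invariance principle \cite{L86} (see also \cite{AV10}).
Consider a $GL_m$-valued cocycle $J$ over an invertible measure-preserving map, with $\log\|J^{\pm1}\|$ integrable.
Suppose that the map and $J$ are measurable for a $\sigma$-algebra $\cF$ whose iterates generate, and that all exponents of $J$ are equal.
Then every invariant probability of the projective cocycle that projects to the base measure has an $\cF$-measurable disintegration.

\begin{prop}\label{t:simple}
We have $\lambda_2<\lambda_1$.
Under every stationary measure of the projective process, $\EV S_1=\lambda_1$.
\end{prop}

\begin{proof}
By \eqref{q:irr} with $\psi\perp F_1$, a vector known at time $0$ almost surely lies outside $F_0$.
Birkhoff's theorem then gives the second claim.
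Similarly, \eqref{q:irr} on $[-1,0]$ with $v\in E_{-1}$ shows that a fixed $\psi\ne0$ is almost surely not orthogonal to $E_0$.

For the first claim we use a pinching and twisting argument (cf.~\cite{BV04}).
Suppose that $m\ge2$.
The cocycles $J$ induced on $E$ and on $H/F$ are conjugate, and all their exponents equal $\lambda_1$.
In each case $\log^+\|J\|$ is integrable and the averages of $\log|\det J|$ have a finite limit, so $\log\|J^{-1}\|$ is integrable too.
By compactness, there is an invariant family of probabilities $\chi_t$ on the lines of $E_t$.
The invariance principle, applied backwards in time, shows that $\chi_t$ is $\cF_t^-$-measurable.
Applied forwards, it shows that the image $\bar\chi_t$ of $\chi_t$ in $H/F_t$ is $\cF_t^+$-measurable.

Suppose that $\chi_0$ charges a proper subspace with positive probability.
Among charged subspaces of least dimension, finitely many have maximal mass.
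Choose a non-zero $\cF_0^-$-measurable $v$ in one of them.
Then $A_1v$ lies, modulo $F_1$, in one of the corresponding subspaces for $\bar\chi_1$.
These are proper and $\cF_1^+$-measurable, which contradicts \eqref{q:irr}.

So $\chi_t$ charges no proper subspace.
For such a measure there is a Euclidean norm, unique up to a factor, in which $\int v\otimes v\,|v|^{-2}\dd\chi_t$ is a multiple of the identity \cite{AMR}.
By uniqueness, the cocycle is conformal for these norms.
The norm associated with $\bar\chi_t$ is an $\cF_t^+$-measurable form $Q_t\ge0$ on $H$ with kernel $F_t$, which we scale so that $\|Q_t\|=1$.
Choose $\cF_0^-$-measurable $v_1,v_2\in E_0$, orthonormal for the norm of $\chi_0$, with $(v_1,\psi_*)\ne0$.
With $v=v_1+\mathrm{i}v_2$, conformality gives $Q_T(A_Tv,A_Tv)=0$ for every integer $T\ge1$.

By Lemma~\ref{t:zero}, this identity remains true with $A_{0,T}^{\eta_*}$ in place of $A_T$.
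Lemma~\ref{t:alg}(iii) then gives $(v,\psi_*)^2\,Q_T(v_*,v_*)\to0$ almost surely.
But $(v,\psi_*)\ne0$, while $Q_T(v_*,v_*)$ is almost surely positive with a law independent of $T$.
This is a contradiction.
\end{proof}

\subsection{Contracting $\pi$}

Consider two directions $\pi,\pi'$ carried by the same flow.
Primes will refer to the second, and we put $U_t=V(\sx_t)+V(\sx_t')$.
We claim that, for all small $\alpha$ and $t\ge1$,
\begin{equation}\label{q:contr}
  \EV\bigl[d(\pi_t,\pi_t')^\alpha\ex^{\alpha U_t}\bigr]\le C\ex^{-ct}\,d(\pi_0,\pi_0')^\alpha\ex^{\alpha U_0}.
\end{equation}
Let $M=2|\lambda_1|+1$ and $\ell_T=\max(\log\|{\wedge^2}A_T\|,-MT)$, which is subadditive.
For integer $T$ put
\[
  Y:=\ell_T-S_T-S_T'+U_T-U_0,
  \quad\text{so that}\quad
  d(\pi_T,\pi_T')\,\ex^{U_T}\le\ex^{Y}d(\pi_0,\pi_0')\,\ex^{U_0}.
\]
It suffices to find $T$ such that $\sup\EV\ex^{\alpha Y}<1$ for all small $\alpha$, the supremum being over initial data.
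Indeed, \eqref{q:contr} then follows by iteration, with \eqref{q:exp} covering the leftover time.

We first note that, uniformly over initial laws with $\EV\ex^{\delta V}$ below a given bound,
\begin{equation}\label{q:unif}
  \EV S_T=\lambda_1T+o(T)
  \quad\text{and}\quad
  \EV\ell_T\le T\max(\lambda_1+\lambda_2,-M)+o(T).
\end{equation}
For the first statement, the time averages of such laws are tight by \eqref{q:V}, and their limit points are stationary.
The function $\sx_0\mapsto\EV S_1$ is $O(V)$, and it is continuous on sublevel sets of $V$ because \eqref{q:exp} gives uniform integrability.
So Prop.~\ref{t:simple} applies to the limit.
For the second, we split $\ell_T$ into long blocks of fixed length and use \eqref{q:harris} and Kingman's theorem.

By Cauchy--Schwarz, \eqref{q:exp} holds for $\Gamma+\Gamma'$ and $U$, with $\delta/2$ in place of $\delta$.
Iterating it,
\[
  \EV\ex^{\delta Y/2}\le C^T\ex^{-\delta(1-\theta)U_0/2}.
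\]
Hence there is $C_3$ such that $\EV\ex^{\alpha Y}\le\ex^{-\alpha}$ whenever $U_0>C_3T$ and $\alpha\le\delta/2$.

Now let $U_0\le C_3T$ and $n=\lceil\sqrt T\rceil$.
By the iterated \eqref{q:exp} and Jensen's inequality, the first $n$ steps contribute at most $Cn+U_0$ to $\EV(\ell_T-S_T-S'_T)$.
For large $T$, \eqref{q:V} bounds $\EV\ex^{\delta V}$ by a fixed constant at all times after $n$.
So \eqref{q:unif} applies to the remaining steps, and $\EV U_T\le C$.
Since $\max(\lambda_1+\lambda_2,-M)<2\lambda_1$, we can fix $T$ so large that $\EV Y\le-1$.
As $\EV\ex^{\delta|Y|/2}\le C_T$ for these initial data, Taylor's formula gives $\EV\ex^{\alpha Y}\le1-\alpha+C_T'\alpha^2$.
This proves \eqref{q:contr}.

From \eqref{q:contr} we have $[P_t\phi]\le C\ex^{-ct}[\phi]$.
Next take arbitrary $\sx_0,\sx_0'\in\mathcal{X}$, no longer with the same flow.
By \eqref{q:harris}, we can couple $\sx_t$ and $\sx_t'$ so that
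\[
  \PR(\om_t\ne\om_t')\le C\ex^{-ct}\bigl(\Phi(\om_0)+\Phi(\om_0')\bigr).
\]
Writing $P_{2t}\phi(\sx_0)=\EV P_t\phi(\sx_t)$, we get
\begin{align*}
  |P_{2t}\phi(\sx_0)-P_{2t}\phi(\sx_0')|
  &\le[P_t\phi]\,\EV\ex^{\alpha V(\sx_t)+\alpha V(\sx_t')}\\
  &\qquad+C|\!|\!|\phi|\!|\!|\,\EV\bigl[\ex^{\alpha V(\sx_t)}+\ex^{\alpha V(\sx_t')};\,\om_t\ne\om_t'\bigr]\\
  &\le C\ex^{-ct}|\!|\!|\phi|\!|\!|\bigl(\ex^{\alpha V(\sx_0)}+\ex^{\alpha V(\sx_0')}\bigr)
\end{align*}
for large $t$, by Cauchy--Schwarz and \eqref{q:V}.
Integrating $\sx_0'$ against any stationary measure proves Thm.~\ref{t:gap}, including uniqueness.
Bounded times are covered by \eqref{q:exp}.\qed

\subsection{Computing the moments of $\|w\|$}

Let $P_t^z\phi(\sx_0):=\EV[\ex^{zS_t}\phi(\sx_t)]$.
For two directions carried by the same flow and $t\in[1,2]$, both $|S_t-S_t'|$ and $d(\pi_t,\pi_t')$ are at most $2\ex^{\Gamma_t+\Gamma_t'}d(\pi_0,\pi_0')$.
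So for $|z|\le1$,
\[
  |\ex^{zS_t}-\ex^{zS_t'}|\le C\ex^{(|z|+\alpha)(\Gamma_t+\Gamma_t')}d(\pi_0,\pi_0')^\alpha .
\]
By \eqref{q:exp}, $P_t^z$ is bounded on $\mathcal{B}_\alpha$ uniformly for $|z|+\alpha\le\delta/2$, and hence analytic in $z$.

We can now use Nagaev's method \cite{HH01}.
By Thm.~\ref{t:gap} and analytic perturbation theory, for small $z$ the operator $P_1^z$ has a simple leading eigenvalue $\ex^{\Xi(z)}$, and the rest of its spectrum lies in a disc of radius $\ex^{-c}$.
Writing $t=n+s$ with $s\in[1,2)$ and expanding $(P_1^z)^nP_s^z1$, we obtain
\begin{equation}\label{q:nag}
  \EV\ex^{zS_t}=\ex^{t\Xi(z)}\bigl(1+O(|z|\ex^{\alpha V(\sx_0)})\bigr)+O\bigl(|z|\ex^{-ct}\ex^{\alpha V(\sx_0)}\bigr),
\end{equation}
with analytic error terms.
Differentiating at $z=0$ and using Prop.~\ref{t:simple} gives $\Xi'(0)=\lambda_1$ and \eqref{q:bias}.

For real $z$, \eqref{q:nag} gives $t^{-1}\log\EV\ex^{zS_t}\to\Xi(z)$.
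Here the lower bound is obtained first on a fixed sublevel set of $V$, and then for all $\sx_0$, because by \eqref{q:V} that set is reached with positive probability.
Once we know that $\varsigma>0$, \eqref{q:be} follows from \eqref{q:nag} by Esseen's smoothing inequality, and \eqref{q:ldp} by the G\"artner--Ellis theorem.

Suppose then that $\varsigma=0$, and work in the stationary state, where $\pi_t$ spans $E_t$.
The function $\phi_0(\sx_0)=\EV S_1$ is the derivative of $P_1^z1$ at $z=0$, so it lies in $\mathcal{B}_\alpha$.
So does $\phi=\sum_{n\ge0}P_n(\phi_0-\lambda_1)$.
The process $S_n-n\lambda_1+\phi(\sx_n)-\phi(\sx_0)$ is a martingale with stationary increments.
By \eqref{q:nag} its variance is bounded, so it vanishes:
\begin{equation}\label{q:cob}
  S_n=n\lambda_1+\phi(\sx_0)-\phi(\sx_n).
\end{equation}

Let $\psi_t$ be an $\cF_t^+$-measurable unit normal to $F_t$.
Attach to the same future two pasts that are independent given $\om_0$, with directions $\pi_0$ and $\pi_0'$.
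Then $S_n-S_n'\to\log|(\pi_0,\psi_0)/(\pi_0',\psi_0)|$, while $\phi(\sx_n)-\phi(\sx_n')\to0$ in probability by \eqref{q:contr}.
By \eqref{q:cob}, the quantity $h_t:=\phi(\sx_t)-\log|(\pi_t,\psi_t)|$ at $t=0$ is the same for both pasts.
Hence $h_t$ is $\cF_t^+$-measurable.
Using \eqref{q:cob} once more,
\[
  (A_1\pi_0,\psi_1)^2=\exp2\bigl(\lambda_1+\phi(\sx_0)-h_1\bigr).
\]
By Lemma~\ref{t:zero}, this holds with every $A^\eta_{0,1}$ in place of $A_1$, contradicting Lemma~\ref{t:alg}(ii).\qed

\section{Galerkin truncation: the equations with cut-off}\label{s:gal}

Let $\lambda_1^N$ be the top exponent when \eqref{q:sns} and \eqref{q:w} are both projected onto the modes $|k|\le N$.

Lemmas~\ref{t:glob} and~\ref{t:steer} and Props.~\ref{t:short} and~\ref{t:exp} hold for the truncated system, with constants independent of $N\ge N_0$.
Indeed, their proofs use only Duhamel's formula and pairings with functions in the range of the projection, so the projection does not affect any estimate.
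The controls lie in that range by the last sentence of Lemma~\ref{t:alg}(i).
This leads to:

\begin{theorem}\label{t:gal}
Assume \eqref{q:noise}, and let $\kappa>0$ and $\rho\in\{0,1\}$.
Then $\lambda_1^N\to\lambda_1$ as $N\to\infty$.
\end{theorem}

\begin{proof}
In finite dimensions the top exponent is attained: there is a stationary measure $\nu_N$ of the truncated projective process under which $\EV S_1^N=\lambda_1^N$ \cite[Ch.~III]{K86}.
By \eqref{q:V}, $\nu_N(\ex^{\delta V})\le C$, so these measures are tight.

If initial data converge within a sublevel set of $V$, the Galerkin solutions converge in probability to the solution of \eqref{q:sns} in $C([0,1];H)$.
By \eqref{q:b1} and Duhamel's formula, the solutions of \eqref{q:w} converge as well.
Every limit point of $\nu_N$ is therefore invariant under $P_1$, and equals $\nu$ by Thm.~\ref{t:gap}.
The variables $S_1^N$ are uniformly integrable by \eqref{q:exp}, so $\lambda_1^N$ converges to the mean of $S_1$ under $\nu$, which is $\lambda_1$.
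\end{proof}

Subadditivity alone would only give $\limsup\lambda_1^N\le\lambda_1$.
The reverse inequality shows that a positive exponent which persists as the resolution is refined belongs to the full equations.
Bedrossian and Punshon-Smith \cite{BP24} proved positivity for Galerkin truncations at small viscosity.
Their threshold viscosity depends on $N$, however, so Thm.~\ref{t:gal} does not turn their result into a proof that $\lambda_1>0$.

\appendix
\section{Proofs of basic inequalities}\label{s:ab}

For \eqref{q:b1}, we write $B(g,w)=\gb\cdot(w\,u_g+\rho\,g\,u_w)$ and use $\|u_g\|_{L^4}\le C\|g\|$ and $L^{4/3}\subset H^{-1/2}$.
The same form gives \eqref{q:b2} for $s=0$, since $\|g\|_{L^\infty}+\|u_g\|_{L^\infty}\le C\|g\|_{3/2}$.
For $s=1$ we use the form in \eqref{q:w} and $\|u_w\|_{L^\infty}\le C\|w\|_1$.

Let $l=-j-k$.
Then $|j\wedge k|\le|l|\min(|j|,|k|)$ and $\bigl||j|^2-|k|^2\bigr|\le|l|(|j|+|k|)$, so
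\[
  |b(j,k)|\le2|l|^2|j|^{-1}|k|^{-\rho}.
\]
Cauchy--Schwarz in $k$, together with $\sum|l|^2|\hat\psi_l|\le C\|\psi\|_{7/2}$, gives \eqref{q:b3}.

For the last two inequalities, note that $(u_g\cdot\gb|\gb|^s\psi,|\gb|^s\psi)=0$.
For $s\ge1$, the commutator of $|\gb|^s$ with $u_g\cdot\gb$ has coefficients
\[
  |j\wedge k|\,|j|^{-2}\,\bigl||j+k|^s-|k|^s\bigr|\le C\bigl(|j|^{s-1}|k|+|k|^s\bigr)\le C\bigl(|j|^s+|k|^s\bigr).
\]
We apply Young's convolution inequality.
The last bound, with $s=3/2$ and $\sum|\hat g_j|\le C\|g\|_{9/8}$, gives \eqref{q:b4}.
The middle one, with $s=7/2$, gives \eqref{q:b5}.

\section{Proof of Lemma~\ref{t:alg}}\label{s:alg}

(i) For $j=-k-l$, put $\gamma(k,l)=|j|\,|k|^\rho\,|b(j,k)|$.
We claim that each $k$ can be assigned an $l\in\{\pm(1,0),\pm(0,1),\pm(1,1)\}$ with $\gamma(k,l)\ge c$ and $0<|j|\le\max(|k|,N_0)$.

As $|k|\to\infty$, with $\hat k=k/|k|$,
\[
  \gamma(k,l)=|\hat k\wedge l|\,|2\hat k\cdot l|^\rho+o(1).
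\]
One of $l=(1,0)$ and $l=(1,1)$ has $|\hat k\wedge l|\,|\hat k\cdot l|\ge c$, and we choose its sign so that $k\cdot l<0$.
This handles all large $k$.
For each of the finitely many others, we take a unit $l$ with $k\wedge l\ne0$ and choose its sign so that $|k+l|\ne|k|$.

The modes $|k|\le2R(w)$ carry at least $3/4$ of $\|w\|^2$, and hence of $\|w\|_{-\rho}^2$.
One of the six vectors $l$ is assigned to a set of these modes that carries at least $\|w\|_{-\rho}^2/8$.
Now $(B(g,w),e_l)=\sum_kb(-k-l,k)\,\hat g_{-k-l}\hat w_k$.
Equality in Cauchy--Schwarz over that set gives a complex $g$ with $\|g\|_{-1}=1$ and $(B(g,w),e_l)\ge c\|w\|_{-\rho}$.
It remains to take real or imaginary parts of $g$ and $e_l$, and to normalise.

(ii) Suppose that the function is constant.
We differentiate twice at $\eta=0$, in the direction $e_j$ near a time $s_1$ and $e_{j'}$ near a time $s_2$, where $0<s_1<s_2<1$.
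With $q=k+j$ and $k'=q+j'$, this gives
\[
  \textstyle\sum_kb(j,k)\,b(j',q)\,\hat v_k\hat\psi_{-k'}\,
  \ex^{-\kappa(s_1|k|^2+(s_2-s_1)|q|^2+(1-s_2)|k'|^2)}=0 .
\]
If $j\wedge j'\ne0$, the coefficients of $s_1$ and $s_2$ in the exponent determine $k$.
An absolutely convergent series of distinct exponentials that vanishes on an open set has zero coefficients, so every term vanishes.

Choose $k$ and $k'$ with $\hat v_k\hat\psi_{-k'}\ne0$.
As $\psi$ is real, we may assume that $k'\ne k$.
For $q$ outside finitely many lines and circles, $j=q-k$ and $j'=k'-q$ satisfy $j\wedge j'\ne0$ and $b(j,k)\,b(j',q)\ne0$.
This is a contradiction.

(iii) Let $\eta_*=\eps\sum_{j\in\mathcal{J}}e_j$ with $\mathcal{J}=\{(\pm1,\pm2)\}$, and consider $\mathcal{L}=\kappa\Delta-B(\eta_*,\cdot)$.
At $\eps=0$ the top eigenvalue is $-\kappa$, with eigenspace spanned by the four modes $|k|=1$.
No $j\in\mathcal{J}$ joins two of these modes.
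So this eigenvalue splits into $-\kappa+\eps^2m_i/\kappa+o(\eps^2)$, where the $m_i$ are the eigenvalues of the matrix
\[
  \sum_{q:\ q-k,\,k'-q\in\mathcal{J}}\frac{b(k'-q,q)\,b(q-k,k)}{|q|^2-1},\qquad|k|=|k'|=1 .
\]
This matrix is diagonal in the basis $\cos x_1$, $\sin x_1$, $\cos x_2$, $\sin x_2$.
With $\gamma_n=\frac15-\rho/n$, its entries are
\[
  m_1=-\tfrac87\gamma_1\gamma_8,\qquad
  m_2=m_1-\tfrac{16}3\gamma_1\gamma_4,\qquad
  m_3=m_4=-2\gamma_1\bigl(\tfrac19\gamma_{10}+\gamma_2\bigr).
\]
For $\rho=0$ we have $25m_1=-8/7$, $m_2<m_1$ and $25m_3=-20/9$.
For $\rho=1$ we have $m_1=12/175$, while $m_2$ and $m_3$ are negative.
In both cases $m_1$ is strictly the largest.

For small $\eps$, the real sectorial operator $\mathcal{L}$ therefore has a simple real eigenvalue $\lambda_*$, and the rest of its spectrum has smaller real part.
Hence $\ex^{-\lambda_*T}\ex^{T\mathcal{L}}$ converges in norm to the spectral projection of $\lambda_*$, which has rank one.\qed

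\bigskip\hbox to\hsize{\qquad\hrulefill\qquad}\medskip

\begin{thebibliography}{99}
\bibitem{AMR} C. Auderset, C. Mazza and E. Ruh, Angular Gaussian and Cauchy estimation, J. Multivariate Anal. 93 (2005).
\bibitem{AV10} A. Avila and M. Viana, Extremal Lyapunov exponents: an invariance principle and applications, Invent. Math. 181 (2010).
\bibitem{BT73} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, Arch. Rational Mech. Anal. 50 (1973).
\bibitem{BHT} G. K. Batchelor, I. D. Howells and A. A. Townsend, Small-scale variation of convected quantities like temperature in turbulent fluid, Part 2, J. Fluid Mech. 5 (1959).
\bibitem{BP24} J. Bedrossian and S. Punshon-Smith, Chaos in stochastic 2d Galerkin--Navier--Stokes, arXiv:2106.13748.
\bibitem{BV04} C. Bonatti and M. Viana, Lyapunov exponents with multiplicity 1 for deterministic products of matrices, Ergodic Theory Dynam. Systems 24 (2004).
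\bibitem{B88} P. Bougerol, Th\'eor\`emes limite pour les syst\`emes lin\'eaires \`a coefficients markoviens, Probab. Theory Related Fields 78 (1988).
\bibitem{BH91} N. Bouleau and F. Hirsch, \emph{Dirichlet forms and analysis on Wiener space}, de Gruyter, 1991.
\bibitem{EMS} W. E, J. C. Mattingly and Ya. Sinai, Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation, Comm. Math. Phys. 224 (2001).
\bibitem{FGT} C. Foias, C. Guillop\'e and R. Temam, New a priori estimates for Navier--Stokes equations in dimension 3, Comm. Partial Differential Equations 6 (1981).
\bibitem{F63} H. Furstenberg, Noncommuting random products, Trans. Amer. Math. Soc. 108 (1963).
\bibitem{GTQ} C. Gonz\'alez-Tokman and A. Quas, A concise proof of the multiplicative ergodic theorem on Banach spaces, J. Mod. Dyn. 9 (2015).
\bibitem{HM11} M. Hairer and J. C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, Progr. Probab. 63, Birkh\"auser, 2011.
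\bibitem{HPRY} M. Hairer, S. Punshon-Smith, T. Rosati and J. Yi, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations, arXiv:2411.10419.
\bibitem{HR23} M. Hairer and T. Rosati, Spectral gap for projective processes of linear SPDEs, arXiv:2307.07472.
\bibitem{HH01} H. Hennion and L. Herv\'e, \emph{Limit theorems for Markov chains and stochastic properties of dynamical systems by quasi-compactness}, Lecture Notes in Math. 1766, Springer, 2001.
\bibitem{JW} M. S. Jolly and D. Wirosoetisno, The Batchelor--Howells--Townsend spectrum: large velocity case, arXiv:2312.12662.
\bibitem{K86} Yu. Kifer, \emph{Ergodic theory of random transformations}, Birkh\"auser, 1986.
\bibitem{KS12} S. Kuksin and A. Shirikyan, \emph{Mathematics of two-dimensional turbulence}, Cambridge Univ. Press, 2012.
\bibitem{LP82} \'E. Le Page, Th\'eor\`emes limites pour les produits de matrices al\'eatoires, Lecture Notes in Math. 928, Springer, 1982.
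\bibitem{LR95} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. Partial Differential Equations 20 (1995).
\bibitem{L86} F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{LLL} Z. Lian, R. Liu and K. Lu, Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise, arXiv:2608.18075.
\bibitem{PR} S. Punshon-Smith and T. Rosati, Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations, arXiv:2609.01697.
\bibitem{R25} K. Rowan, Superexponential dissipation enhancement on $\mathbb{T}^d$, preprint, 2025.
\bibitem{R82} D. Ruelle, Characteristic exponents and invariant manifolds in Hilbert space, Ann. of Math. 115 (1982).
\end{thebibliography}

\end{document}
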